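\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\one}{\mathbf{1}}

\title{Local Brownian Structure of Nonlinear Stochastic Heat Equations}
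\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the law of the profile $x\mapsto u_t(x)$, at a fixed time $t>0$, of the equation
$\partial_tu=\frac12\partial_x^2u+b(u)+\sigma(u)\dot W$, where $\dot W$ is a space-time white noise and $\sigma$ is nondegenerate and of class $C_b^3$.
For a scalar equation we prove that this law is equivalent, on every compact interval, to the law of the diffusion $dX=\sigma(X)dB$.
Hence the profile is a semimartingale in $x$, and its Lamperti transform has the same null sets as Brownian motion.
For a system, the equivalence holds if and only if $(\sigma\sigma^\top)^{-1}$ is the Hessian of a function.
The main tools are an approximate Burke theorem for a chain of SDEs in the space variable, and a mild stochastic sewing estimate which compares this chain with the heat equation.
\end{abstract}

\noindent\textit{MSC2020 subject classifications}: 60H15, 60G30, 60L50.

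\section{Introduction}
\label{Sec1}
Stochastic heat equations driven by space-time white noise,
\begin{equation}\label{she}
\partial_tu=\tfrac12\partial_x^2u+b(u)+\sigma(u)\dot W,\qquad t>0,\ x\in\R,
\end{equation}
have been a basic model of SPDE theory since the lectures of Walsh \cite{Wal86}.
At a fixed time, the solution has the H\"older regularity of Brownian motion in $x$. It is natural to ask whether it is locally Brownian in the much stronger sense of absolute continuity.
The answer is known in two cases.
For constant $\sigma$, the solution is a Gaussian process perturbed by a drift. Girsanov's theorem removes the drift, and its time-shifted version, due to Mattingly and Suidan \cite{MS05} and Mattingly et al.\ \cite{MRS22}, removes some singular drifts too.
For linear $\sigma$ and $b=0$, the logarithm of a positive solution solves the KPZ equation, which preserves Brownian motion by Bertini and Giacomin \cite{BG97}. Other initial data were compared with the Brownian one by Quastel and Remenik \cite{QR11} and Hairer \cite{Hai13}, and Corwin and Hammond \cite{CH16} derived local absolute continuity from a Gibbs property.

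For a general $\sigma$, the known results concern increments.
Posp\'i\v{s}il and Tribe \cite{PT07} computed the quadratic variation in $x$.
Foondun et al.\ \cite{FKM15} approximated the increments of $u$ by $\sigma(u)$ times Gaussian increments, and Hairer and Pardoux \cite{HP15} gave local expansions of higher order.
See Dalang et al.\ \cite{DNP25} and Qian et al.\ \cite{QTWX26} for recent uses of such linearizations.
These results do not identify the null sets of the profile. To our knowledge, it has remained open for non-affine $\sigma$ whether the profile is locally absolutely continuous with respect to a diffusion, and even whether it is a semimartingale.

We answer the question of absolute continuity for equations and systems \eqref{she} with $b$ bounded and Borel, and $\sigma\in C_b^3(\R^d,\R^{d\times d})$ with bounded inverse.
For a compact interval $I$, let $\nu_I$ be the law of
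\begin{equation}\label{diff}
dX(x)=\sigma(X(x))\,dB(x),\qquad x\in I,
\end{equation}
started from a standard Gaussian vector. Theorems \ref{equiv} and \ref{sing} show that, for every $t>0$,
\[
\Law(u_t|_I)\text{ is equivalent to }\nu_I
\quad\Longleftrightarrow\quad
(\sigma\sigma^\top)^{-1}=\nabla^2\varphi\text{ for some function }\varphi .
\]
The condition on the right always holds when $d=1$. In that case $F(u_t)$, with $F'=1/\sigma$, has the same null sets on $I$ as a Brownian motion with a Gaussian starting point.
If the integrability condition for $\varphi$ fails almost everywhere, the two laws are mutually singular.
For $d=1$ we also obtain absolute continuity under purely local assumptions (Theorem \ref{local}). This covers arbitrary boundary conditions and the density of super-Brownian motion.

The difficulty is that no invariant measure is available in closed form, while the first nonlinear correction to the Gaussian approximation lies just outside the Cameron--Martin space.
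We therefore replace the last instants of the evolution by infinitely many SDEs in the space variable. Each of them maps a profile $U$ to a profile $V$ through
\[
dV=N(U-V)\,dx+\sigma(V)\,dB(x),
\]
with alternating directions and with $N\to\infty$.
For linear $\sigma$ this is a step of the semi-discrete polymer of O'Connell and Yor \cite{OY01}, which preserves geometric Brownian motion by their analogue of Burke's theorem.
Our first step is to show that, under the Hessian condition, a nonlinear step changes the entropy relative to a diffusion by a summable amount. The argument is in the spirit of Yau's method \cite{Yau91}.

Our second step is to compare the chain with \eqref{she}, although one is defined by It\^o integrals in space and the other by It\^o integrals in time.
Here we use the idea of the mild stochastic sewing lemma of Liang and Tang \cite[Lemma 3.3]{LT24}, which builds on L\^e \cite{Le20} and Gubinelli and Tindel \cite{GT10}; see also Li and Sieber \cite{LS22}.
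Both evolutions are compared with the same frozen germ. The conditionally centered parts of the errors add up in squares, and the heat semigroup converts their spatial regularity into powers of the time step.
The resulting error is small enough to be removed by a dyadic form of the time-shifted Girsanov transformation of \cite{MS05}.

The converse is proved with a cubic statistic averaged over scales. Polynomial statistics were used to prove singularity for other SPDEs by Hairer et al.\ \cite{HKN24}. The Hessian condition plays the role that the trilinear condition plays for coupled KPZ equations in Funaki and Hoshino \cite{FH17}.

Section \ref{Sec2} fixes the notation and recalls the facts we need.
Section \ref{Sec3} constructs the chain, bounds its entropy and couples it with the heat equation.
The main theorems are proved in Section \ref{Sec4} and applied to concrete equations in Section \ref{Sec5}.

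\section{Preliminaries}
\label{Sec2}
We fix $\sigma\in C_b^3(\R^d,\R^{d\times d})$ with $\sigma^{-1}$ bounded, and set $a:=\sigma\sigma^\top$ and $g:=a^{-1}$.
The noise $W$ is an $\R^d$-valued space-time white noise on a filtered space $(\Omega,\F,(\F_s),\PP)$ with the usual conditions, and $\|\cdot\|_p$ is the norm of $L^p(\Omega)$, $2\le p<\infty$.
We write $G_r(x):=(2\pi r)^{-1/2}e^{-x^2/2r}$, and $S_r$ for convolution with $G_r$.
Intervals have positive length.
The relation $A\lesssim B$ means $A\le CB$, where $C$ does not depend on the scale parameters ($N,k,k_0,n,n_0,\ell$) or on the space and time variables. We write $A\asymp B$ if $A\lesssim B\lesssim A$.

\subsection{Relative entropy}
For probability measures on a Polish space,
\begin{equation}\label{DV}
\Ent(\mu|\nu)=\sup_{\Psi}\Big\{\int\Psi\,d\mu-\log\int e^{\Psi}d\nu\Big\},
\end{equation}
where $\Psi$ ranges over bounded Borel functions or over bounded continuous functions.
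We use the following standard properties \cite{DE97}.
Relative entropy is convex, decreases under measurable maps, and is jointly lower semicontinuous for weak convergence.
On $C(I,\R^d)$ it is the supremum of the relative entropies of the finite-dimensional marginals.
Finally, $|\mu(A)-\nu(A)|^2\le\Ent(\mu|\nu)/2$ for every Borel set $A$ (Pinsker's inequality).

\subsection{Diffusions and Hessian metrics}
Define the tensor
\[
\cT^{\alpha_1\alpha_2\alpha_3}:=\sum_{l}\big(a^{\alpha_3l}\partial_la^{\alpha_1\alpha_2}-a^{\alpha_1l}\partial_la^{\alpha_3\alpha_2}\big).
\]
It vanishes when $d=1$. We also set
\[
m(dv):=\sqrt{\det g(v)}\,dv,\qquad \gamma:=-\tfrac14\log\det g,\qquad \beta:=a\nabla\gamma,\qquad
\cL:=\tfrac12a:\nabla^2+\beta\cdot\nabla .
\]

\begin{lemma}\label{hess}
We have $\cT\equiv0$ if and only if $g=\nabla^2\varphi$ for some $\varphi\in C^5(\R^d)$. In that case $\cL$ is symmetric with respect to $m$.
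\end{lemma}
\begin{proof}
Since $\partial_la=-a(\partial_lg)a$, we have
$\cT^{\alpha_1\alpha_2\alpha_3}=-\sum_{i,j,l}a^{\alpha_1i}a^{\alpha_2j}a^{\alpha_3l}(\partial_lg_{ij}-\partial_ig_{lj})$.
Thus $\cT(v)=0$ exactly when $\partial_lg_{ij}(v)$ is symmetric in its three indices. Two applications of the Poincar\'e lemma give the first claim.
The symmetry also gives $\sum_i\partial_ia^{ij}=-(a\nabla\log\det g)^j$. Hence
$\cL=\frac12(\det g)^{-1/2}\nabla\cdot(\sqrt{\det g}\,a\nabla)$.
\end{proof}

Suppose that $\cT\equiv0$ and fix $L\ge3$.
Let $\nu^m$ be the $\sigma$-finite law on $C([0,L],\R^d)$ of the diffusion $X$ with generator $\cL$ and initial measure $m$.
By Lemma \ref{hess}, it is stationary and invariant under the reflection $x\mapsto L-x$.
Let $\pi(v):=ce^{-|v|}$, with $c$ chosen so that $\int\pi\,dm=1$, and put
\[
\nu:=\pi(X(0))\,\nu^m .
\]
Since $\beta$ is bounded, the image of $\nu$ under restriction to any $I\subset[0,L]$ is equivalent to $\nu_I$.
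For a random path $U$ on $[0,L]$ we write $\Ent(U):=\Ent(\Law(U)|\nu)$.
The next statement is Girsanov's theorem under a finite entropy condition; see F\"ollmer \cite{Fol85} and L\'eonard \cite{Leo12}.

\begin{proposition}\label{follmer}
If $\Ent(U)<\infty$, then there are a Brownian motion $B^\circ$ and a predictable process $\vartheta$ in the filtration of $U$ such that
\[
dU=\big(\beta(U)+\sigma(U)\vartheta\big)dx+\sigma(U)\,dB^\circ,\qquad \E\int_0^L|\vartheta|^2dx\le2\Ent(U).
\]
\end{proposition}

\subsection{Admissible fields}
To allow localization, we consider fields that solve the equation only on an interval.

\begin{definition}\label{adm}
Let $t>0$ and let $J$ be a bounded open interval. An adapted field $u$, continuous on $(0,t]\times\R$, is admissible on $J$ if, for $s\le t$,
\[
u_s(x)=S_su_0(x)+\int_0^sS_{s-r}(b_r^0+\partial_xb_r^1)(x)\,dr+\int_0^s\!\!\int G_{s-r}(x-y)\Sigma_r(y)\,W(dr,dy).
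\]
Here $u_0$ is bounded and $\F_0$-measurable, the fields $b^0,b^1,\Sigma$ are bounded and predictable, and
$b_r^1(y)=0$ and $\Sigma_r(y)=\sigma(u_r(y))$ for $y\in J$.
\end{definition}

The BDG inequality and the usual heat kernel bounds give, for $s,s'\in[t/2,t]$ and $x,x'\in\R$,
\begin{equation}\label{holder}
\|u_s(x)\|_p\lesssim1,\qquad \|u_s(x)-u_{s'}(x')\|_p\lesssim|s-s'|^{1/4}+|x-x'|^{1/2}.
\end{equation}

\section{Sweeps and sewing}
\label{Sec3}
We now construct a random path whose law is equivalent to $\nu$ and, on a given interval, close to the law of an admissible field.
Paths on $[0,L]$ are extended to $\R$ by their boundary values.

\subsection{A chain of sweeps}
\begin{definition}
Let $N\ge3$ and $\varepsilon:=1/N$. Let a continuous random path $U$ on $[0,L]$, a Brownian motion $B$ and a standard Gaussian vector $Z$ be independent. The forward sweep of $U$ with rate $N$ is the solution on $[0,L]$ of
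\[
dV=N(U-V)\,dx+\sigma(V)\,dB,\qquad V(0)=U(0)+\varepsilon^{1/2}\sigma(U(0))Z .
\]
The backward sweep is obtained by reflecting $U$, taking the forward sweep, and reflecting the result.
\end{definition}

With $\rho(x):=Ne^{-Nx}\one_{x>0}$, the forward sweep satisfies, for $x\in[0,L]$,
\begin{equation}\label{mildV}
V(x)=\rho*U(x)+e^{-Nx}\varepsilon^{1/2}\sigma(U(0))Z+\varepsilon\int_0^L\rho(x-y)\sigma(V(y))\,dB(y).
\end{equation}
We call $U$ regular if, for every $p$,
\[
[U]_p:=\|U(0)\|_p+\sup_{x\ne y}\frac{\|U(x)-U(y)\|_p}{|x-y|^{1/2}}<\infty .
\]
Set
\[
N_k:=k^{9/4},\qquad\varepsilon_k:=k^{-9/4}.
\]
Given $k_0\ge2$ and a regular path $U_{k_0}$, the \emph{chain} is defined as follows. For $k>k_0$, $V_k$ is the forward sweep of $U_{k-1}$, and $U_k$ is the backward sweep of $V_k$. Both sweeps have rate $N_k$, and every sweep uses new independent noises.

\begin{lemma}\label{reg}
For every $p$, uniformly in $k>k_0$ and $x$,
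\[
[U_k]_p+[V_k]_p\lesssim1,\qquad \|V_k(x)-U_{k-1}(x)\|_p+\|U_k(x)-V_k(x)\|_p\lesssim\varepsilon_k^{1/2}.
\]
The constants depend on the initial path only through $[U_{k_0}]_p$.
There is a continuous random path $U_\infty$ such that $U_k(x)\to U_\infty(x)$ almost surely for each $x$.
\end{lemma}
\begin{proof}
Let $V$ be a forward sweep of $U$ and let $\psi$ be piecewise $C^1$. Let $\chi$ solve $\chi-\varepsilon\chi'=\psi$ with $\chi(L)=0$. Integration by parts gives
\begin{align*}
\int_0^L\psi\,dV&=\int_0^L\chi\,dU-\chi(0)\varepsilon^{1/2}\sigma(U(0))Z+\int_0^L(\psi-\chi)\sigma(V)\,dB,\\
\|\psi\|_{L^2}^2&=\|\chi\|_{L^2}^2+\varepsilon\chi(0)^2+\|\psi-\chi\|_{L^2}^2 .
\end{align*}
Hence $\int\psi\,dV-\int\chi\,dU$ is centered given the earlier sweeps, and its squared $L^p$-norm is $\lesssim\|\psi\|_{L^2}^2-\|\chi\|_{L^2}^2$. The reflected statement holds for backward sweeps.

Apply this to the last sweep with $\psi=\one_{[x,y]}$, then to the preceding sweep with $\chi$ in place of $\psi$, and so on.
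This writes an increment of $U_k$ or $V_k$ as a sum of martingale differences plus the same increment for the chain with $\sigma=0$.
By Burkholder's inequality and telescoping, the sum has $L^p$-norm $\lesssim|x-y|^{1/2}$.
For $\sigma=0$, a forward sweep is $V(x)=\int\rho(z)U((x-z)^+)\,dz$, which does not increase the H\"older seminorm in $[\,\cdot\,]_p$.
So these seminorms are bounded uniformly in $k$.

The second estimate now follows from \eqref{mildV}. Since $\sum_k\varepsilon_k^{1/2}<\infty$, it gives the bound at $x=0$ and the convergence. The limit has a continuous version by Kolmogorov's criterion.
\end{proof}

\subsection{An approximate Burke theorem}
The following estimate is the point at which the Hessian structure enters.

\begin{proposition}\label{burke}
Assume $\cT\equiv0$. Let $U$ be regular with $\Ent(U)<\infty$, and let $V$ be a forward or backward sweep of $U$ with rate $N$. Then
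\[
\Ent(V)\le\Ent(U)+C\Big(\frac{\log N}{N}\Big)^{1/2}\big(1+\Ent(U)\big),
\]
where $C$ depends only on $\sigma$, $L$ and upper bounds for the numbers $[U]_p$.
\end{proposition}
\begin{proof}
We first treat a forward sweep.

\emph{Step 1: an approximate intertwining.}
For $u,v\in\R^d$ put $D:=u-v$ and
\[
\cB(u,v):=\varphi(u)-\varphi(v)-\nabla\varphi(v)\cdot D,\qquad
\Theta:=-N\cB+\gamma(u)-\gamma(v),\qquad\Lambda:=e^{\Theta}.
\]
Then $\cB\asymp|D|^2$ and $\cB=\frac12D\cdot g(v)D+O(|D|^3)$.
With $\bar g:=\int_0^1g(v+rD)\,dr$, we have $\nabla_u\cB=\bar gD$ and $\nabla_v\cB=-g(v)D$. In particular,
\begin{equation}\label{drift}
\beta(v)+a(v)\nabla_v\Theta=N(u-v).
\end{equation}
Direct computation also gives
$\cL_u\cB=\frac d2+\beta(u)\cdot\bar gD$ and $\cL_v\cB=\frac d2+\beta(v)\cdot g(v)D$.
It follows that
\[
R:=\Lambda^{-1}(\cL_u-\cL_v)\Lambda=R_0+NR_1+N^2R_2,
\]
where
\begin{align*}
R_0&=\big(\cL\gamma+\tfrac12\beta\cdot\nabla\gamma\big)(u)+\big(\cL\gamma-\tfrac12\beta\cdot\nabla\gamma\big)(v),\\
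R_1&=2\big(g(v)\beta(v)-\bar g\beta(u)\big)\cdot D,\qquad
R_2=\tfrac12D\cdot\big(\bar g\,a(u)\,\bar g-g(v)\big)D .
\end{align*}
Regard these as functions of $(v,D)$. The function $R_0$ is of class $C_b^1$. The vector in brackets in $R_1$ is of class $C_b^2$ and vanishes at $D=0$. The matrix in brackets in $R_2$ is of class $C_b^3$ and vanishes at $D=0$, and so does its first derivative in $D$, which equals $\frac12\nabla g-\nabla g+\frac12\nabla g$.
Taylor's formula therefore gives, with $w:=N^{1/2}D$,
\begin{equation}\label{RP}
R(u,v)=P(v,w)+O\big(N^{-1/2}(1+|w|^5)\big).
\end{equation}
Here $P(v,\cdot)$ is a polynomial of degree at most four, independent of $N$, whose coefficients are bounded and Lipschitz in $v$.

For fixed $v$, the density of $(N/2\pi)^{d/2}\Lambda(u,v)\,m(du)$ in the variable $w$ differs from the centered Gaussian density with covariance $a(v)$ by $O(N^{-1/2}e^{-c|w|^2})$.
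Hence $\mathcal Z(v):=\int\Lambda(u,v)\,m(du)$ satisfies
\begin{equation}\label{norm}
\log\mathcal Z(v)=\tfrac d2\log(2\pi/N)+O(N^{-1/2}).
\end{equation}
For $\psi\in C_c^\infty(\R^d)$, the symmetry of $\cL$ gives
\[
\iint\psi(v)R\Lambda\,m(du)\,m(dv)=-\int(\cL\psi)\,\mathcal Z\,dm .
\]
Multiply by $(N/2\pi)^{d/2}$ and let $N\to\infty$. The right side tends to $-\int\cL\psi\,dm=0$. Therefore, for a standard Gaussian vector $Z$,
\begin{equation}\label{mean0}
\E P(v,\sigma(v)Z)=0\qquad\text{for every }v\in\R^d .
\end{equation}

\emph{Step 2: reversal.}
Let $q(u,\cdot)$ be the density with respect to $m$ of the Gaussian law with mean $u$ and covariance $a(u)/N$. Then
\begin{equation}\label{qq}
\log q-\Theta=\tfrac d2\log(N/2\pi)+O(|D|+N|D|^3).
\end{equation}
Under $\nu^m\otimes\nu^m$, with coordinates $(U,V)$, define
\begin{align*}
\log\cD&:=\log q(U(0),V(0))+\int_0^L\nabla_v\Theta\circ dV-\int_0^L\Lambda^{-1}\cL_v\Lambda\,dx,\\
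\log\hat\cD&:=\log\frac{\Lambda(U(L),V(L))}{\mathcal Z(V(L))}-\int_0^L\nabla_u\Theta\circ dU-\int_0^L\Lambda^{-1}\cL_u\Lambda\,dx .
\end{align*}
The integrands are evaluated at $(U(x),V(x))$, and $\circ$ denotes the Stratonovich integral.
The two coordinates have zero covariation. So the integrals in $\log\cD$ form the Girsanov exponent which adds the drift $a(V)\nabla_v\Theta$ to $V$.
By \eqref{drift}, the joint law of $U$ and its sweep has density
\[
\mathsf p:=\frac{d\Law(U)}{d\nu}(U)\,\pi(U(0))\,\cD
\]
with respect to $\nu^m\otimes\nu^m$.

Reflection preserves $\nu^m$ and changes the sign of Stratonovich integrals. Thus, for fixed $V$, the integrals in $\log\hat\cD$ form the logarithm of an exponential local martingale of the reflected path $U$. Consequently $\int\hat\cD\,\nu^m(dU)\le1$ for almost every $V$.
Put $\hat{\mathsf p}:=\pi(V(0))\hat\cD$. For bounded $\Psi$, Jensen's inequality gives
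\[
\E\big[\Psi(V)-\log(\mathsf p/\hat{\mathsf p})\big]\le\log\int e^{\Psi(V)}\hat{\mathsf p}\,d(\nu^m\otimes\nu^m)\le\log\int e^\Psi d\nu .
\]
By \eqref{DV}, $\Ent(V)\le\E\log(\mathsf p/\hat{\mathsf p})$.
The chain rule removes the stochastic integrals from this ratio:
\[
\log(\cD/\hat\cD)=(\log q-\Theta)(U(0),V(0))+\log\mathcal Z(V(L))+\int_0^LR(U,V)\,dx .
\]
From now on $D:=U-V$. By \eqref{mildV}, $\|D(x)\|_p\lesssim N^{-1/2}$. Since $\log\pi$ is Lipschitz, \eqref{norm} and \eqref{qq} give
\begin{equation}\label{ent1}
\Ent(V)\le\Ent(U)+CN^{-1/2}+\int_0^L\E R(U(x),V(x))\,dx .
\end{equation}

\emph{Step 3: local equilibrium.}
Take $B^\circ$ and $\vartheta$ from Proposition \ref{follmer}. The pair $(B^\circ,B)$ is a Brownian motion in the filtration generated by $Z$, $U$ and $B$, and
\[
dD=-ND\,dx+\big(\beta(U)+\sigma(U)\vartheta\big)dx+\sigma(U)\,dB^\circ-\sigma(V)\,dB .
\]
Let $\eta:=N^{-1}\log N$, $x\in[\eta,L]$ and $x':=x-\eta$. The vector
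\[
Z_x:=\Big(\frac N{1-N^{-2}}\Big)^{1/2}\int_{x'}^xe^{-N(x-y)}\,d(B^\circ-B)(y)
\]
is standard Gaussian and independent of $V(x')$.
For $y\in[x',x]$, both $U(y)$ and $V(y)$ are within $C\eta^{1/2}$ of $V(x')$ in $L^2$.
Variation of constants on $[x',x]$ therefore yields
\[
\big\|N^{1/2}D(x)-\sigma(V(x'))Z_x\big\|_2\lesssim\eta^{1/2}+N^{-1/2}\int_{x'}^x\rho(x-y)\|\vartheta(y)\|_2\,dy .
\]
By \eqref{mean0}, $\E P(V(x'),\sigma(V(x'))Z_x)=0$. All moments of $N^{1/2}D(x)$ and $Z_x$ are bounded. Hence \eqref{RP} and the Cauchy--Schwarz inequality bound $|\E R(U(x),V(x))|$ by a constant times the right side of the last display.
For $x<\eta$ we use $|\E R|\lesssim1$.
Integrating in $x$ gives $\int_0^L|\E R|\,dx\lesssim\eta^{1/2}+N^{-1/2}\Ent(U)^{1/2}$. Together with \eqref{ent1}, this proves the claim for forward sweeps.

For a backward sweep we reflect all paths. The only change is that the weight $\pi$ now sits at the right endpoint. Step 2 is unaffected, since it only uses the bound on $D$ at that point. Moving the weight back to the left endpoint changes $\Ent(U)$ by at most $\E|U(L)-U(0)|$. So Step 3 applies with $\E\int|\vartheta|^2dx\lesssim1+\Ent(U)$.
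\end{proof}

\begin{theorem}\label{chain}
Assume $\cT\equiv0$. For every $k_0$ and every regular $U_{k_0}$, the law of $U_\infty$ is equivalent to $\nu$.
\end{theorem}
\begin{proof}
By Girsanov's theorem for drifts of linear growth, a sweep of any fixed continuous path has a law equivalent to $\nu$.
For the first sweep, with $U=U_{k_0}$, $V=V_{k_0+1}$ and $N=N_{k_0+1}$, convexity gives
\[
\Ent(V)\le\E\log\frac{q(U(0),V(0))}{\pi(V(0))}+\frac12\E\int_0^L\big|\sigma(V)^{-1}\big(N(U-V)-\beta(V)\big)\big|^2dx<\infty .
\]
The series $\sum_k(N_k^{-1}\log N_k)^{1/2}$ converges. Lemma \ref{reg} and Proposition \ref{burke} then give $\sup_{k>k_0}\Ent(U_k)<\infty$. By lower semicontinuity $\Ent(U_\infty)<\infty$, so $\Law(U_\infty)\ll\nu$.

Conversely, suppose that $\PP(U_\infty\in A)=0$. For $k_1>k_0$, let $(U_k')$ be the chain started at step $k_1$ from the law $\nu$.
Since $\Law(U_{k_1})$ is equivalent to $\nu$, the sequences $(U_k)_{k\ge k_1}$ and $(U_k')_{k\ge k_1}$ have equivalent laws. Hence $\PP(U_\infty'\in A)=0$.
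On the other hand $\Ent(U_{k_1}')=0$, so Proposition \ref{burke} shows that $\Ent(U_\infty')\to0$ as $k_1\to\infty$. Pinsker's inequality gives $\nu(A)=0$.
\end{proof}

\subsection{Sewing the chain to the heat equation}
For a weight $w:\R\to(0,1]$ and a random field $Y$, put $|Y|_w:=\sup_xw(x)\|Y(x)\|_2$.
The next lemma is a discrete form of mild stochastic sewing \cite[Lemma 3.3]{LT24}, stated for the exponents we need.

\begin{lemma}\label{sew}
Let $0<\delta\le h\le1$, and let $s_0<\dots<s_k\le s_0+h$ satisfy $s_i-s_{i-1}\asymp\delta$.
Let $A_i'$ and $A_i''$ be random fields, with $A_i''$ being $\F_{s_i}$-measurable and centered given $\F_{s_{i-1}}$.
Suppose that, for some $M\ge0$ and all $r\in[0,2h]$,
\begin{equation}\label{sewh}
|S_rA_i'|_w\lesssim\delta^2(r+\delta)^{-7/4}+\delta,\qquad
|S_rA_i''|_w^2\lesssim\delta^3(r+\delta)^{-5/2}+M^2\delta(r+\delta)^{-1/2}.
\end{equation}
Then, for $r\in[0,h]$,
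\[
\Big|\sum_{i=1}^kS_{r+s_k-s_i}(A_i'+A_i'')\Big|_w\lesssim\delta(r+\delta)^{-3/4}+h+Mh^{1/4}.
\]
\end{lemma}
\begin{proof}
We have $k\lesssim h/\delta$ and $r+s_k-s_i+\delta\asymp r+(k-i+1)\delta$.
By the triangle inequality, the terms $A_i'$ contribute $\lesssim\delta(r+\delta)^{-3/4}+h$.
At each $x$, the terms $A_i''$ are orthogonal in $L^2(\Omega)$. So the square of their contribution is $\lesssim\delta^2(r+\delta)^{-3/2}+M^2h^{1/2}$.
\end{proof}

The $k$-th pair of sweeps will simulate the heat equation between the times $s_{k-1}$ and $s_k$, where
\[
s_k:=t-2\sum_{i>k}\varepsilon_i^2 .
\]
The following theorem does not require $\cT\equiv0$.

\begin{theorem}\label{couple}
Let $u$ be admissible on $J\subset[1,L-1]$, and let $I\subset J$ be a compact interval.
For large $n_0$, let $U_\infty$ be the limit of the chain started at $k_0=2^{n_0}$ from the law of $u_{s_{k_0}}|_{[0,L]}$. Then
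\[
\Ent\big(\Law(U_\infty|_I)\,\big|\,\Law(u_t|_I)\big)\lesssim2^{-n_0/4}.
\]
\end{theorem}
\begin{proof}
Block $n$ consists of the indices $2^n<k\le2^{n+1}$. Put
\[
t_n:=s_{2^n},\qquad h_n:=t_{n+1}-t_n\asymp2^{-7n/2},\qquad \delta_n:=2^{-9n/2}.
\]
Then $\varepsilon_k^2\asymp\delta_n$ in block $n$, and $h_{n+1}\le h_n$.
Let $I_n:=I+[-2^{-n},2^{-n}]$, and write $|\cdot|_n$ for the norm with weight
\[
w_n(x):=\exp\big(-2^{7n/4}\operatorname{dist}(x,I_n)\big).
\]
These norms decrease with $n$. Since $2^{7n/4}\asymp h_n^{-1/2}$, the operators $S_r$ and $r^{1/2}\partial_xS_r$ with $r\lesssim h_n$ are uniformly bounded for $|\cdot|_n$ and $|\cdot|_{n+1}$.
For large $n$, the weight $w_n$ is at most $\exp(-c2^{7n/4})$ outside $J$.

\emph{Step 1: the coupling.}
We enlarge $\F_0$ by independent Gaussian vectors, to be used as the vectors $Z$ of the sweeps.
Set $U_{k_0}:=u_{s_{k_0}}|_{[0,L]}$ and $\Q_{n_0}:=\PP$, and write
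\[
e_k:=u_{s_k}-U_k,\qquad E_n:=e_{2^n}.
\]
Suppose that the chain is constructed up to $k=2^n$. For $s\in(t_n,t_{n+1}]$ define
\[
c_s:=-\frac2{h_n}\one_{s>t_n+h_n/2}\,\one_{I_n}S_{s-t_n}E_n,\qquad
\widetilde W(ds,dy):=W(ds,dy)-\sigma(u_s(y))^{-1}c_s(y)\,ds\,dy .
\]
On this block $c$ is $\F_{t_n}$-measurable and almost surely square integrable, and $\sigma^{-1}$ is bounded.
Novikov's criterion, applied conditionally on $\F_{t_n}$, gives a Girsanov transform $\Q_{n+1}$ of $\Q_n$. It agrees with $\Q_n$ on $\F_{t_n}$ and makes $\widetilde W$ a white noise on the block. In terms of $\widetilde W$, the equation for $u$ has the additional drift $c$.

For $k$ in block $n$, let $\Delta_k^1$ and $\Delta_k^2$ be the first and second halves of $[s_{k-1},s_k]$. We drive the forward sweep and the reflected backward sweep, respectively, by the Brownian motions
\[
y\mapsto\varepsilon_k^{-1}\widetilde W(\Delta_k^1\times[0,y]),\qquad
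y\mapsto\varepsilon_k^{-1}\widetilde W(\Delta_k^2\times[L-y-\varepsilon_k,L-\varepsilon_k]).
\]
Under $\Q_{n+1}$, the sequence $(U_k)_{k\le2^{n+1}}$ then has the law of the chain. By \eqref{holder}, Lemma \ref{reg} applies with constants independent of $n_0$.
All norms concerning block $n$ are taken under $\Q_{n+1}$. They are finite by induction.
In Steps 2 and 3 we abbreviate $h=h_n$, $\delta=\delta_n$ and $\varepsilon=\varepsilon_k$.

\emph{Step 2: the mild increments of the error.}
Let $\rho$ have rate $N_k$, and put
\[
\kappa^1(z):=(2\varepsilon)^{-1}e^{-|z|/\varepsilon},\qquad\kappa^2(z):=\rho(\varepsilon-z).
\]
Both are centered probability densities, and $\kappa^1$ is the convolution of $\rho$ with its reflection.
Applying \eqref{mildV} to the two sweeps gives, for $x\in\R$,
\[
U_k(x)=\kappa^1*U_{k-1}(x)+\sum_{j=1}^2\int\kappa^j(x-z)\Sigma_k^j(z)\,\widetilde W(\Delta_k^j\times dz)+\mathcal R_k(x).
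\]
Here $\Sigma_k^1(z):=\sigma(V_k(z))\one_{[0,L]}(z)$ and $\Sigma_k^2(z):=\sigma(U_k(z+\varepsilon))\one_{[0,L]}(z+\varepsilon)$. The integrals are It\^o integrals in increasing $z$ for $j=1$ and in decreasing $z$ for $j=2$.
The field $\mathcal R_k$ collects the boundary terms and the effect of the extension beyond $[0,L]$. It is bounded in $L^2(\Omega)$ uniformly on $\R$, and it is $O(e^{-N_k})$ on $[1,L-1]$.
It follows that
\[
e_k-S_{s_k-s_{k-1}}e_{k-1}=\int_{s_{k-1}}^{s_k}S_{s_k-s}c_s\,ds+A_k'+A_k'',
\]
where
\begin{align*}
A_k'&:=(G_{2\varepsilon^2}-\kappa^1)*U_{k-1}+\int_{s_{k-1}}^{s_k}S_{s_k-s}(b_s^0+\partial_xb_s^1)\,ds-\mathcal R_k,\\
A_k''&:=\int_{s_{k-1}}^{s_k}\!\int G_{s_k-s}(\cdot-z)\Sigma_s(z)\,\widetilde W(ds,dz)-\sum_j\int\kappa^j(\cdot-z)\Sigma_k^j(z)\,\widetilde W(\Delta_k^j\times dz).
\end{align*}
The field $A_k''$ is centered given $\F_{s_{k-1}}$. We check \eqref{sewh} for the norm $|\cdot|_{n+1}$, with
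\[
M:=\delta^{1/4}+\max_{2^n\le k\le2^{n+1}}|e_k|_{n+1}.
\]

The kernels $G_{2\varepsilon^2}$ and $\kappa^1$ have the same moments up to order three. By Lemma \ref{reg}, $\|\partial_x^4S_rU_{k-1}(x)\|_2\lesssim r^{-7/4}$.
Taylor's formula bounds $S_r$ applied to the first term of $A_k'$ by $C\delta^2r^{-7/4}$, and the H\"older estimate bounds it by $C\delta^{1/4}$.
The term with $b^0$ is $O(\delta)$. The terms with $b^1$ and $\mathcal R_k$ are also $O(\delta)$, because the weight is exponentially small outside $J$. This proves the first bound in \eqref{sewh}.

For $A_k''$ we insert the frozen coefficient $\bar\sigma(z):=\sigma(U_{k-1}(z))$. It is $\F_{s_{k-1}}$-measurable, so its It\^o integrals in time and in space coincide. Thus $S_rA_k''(x)$ is the sum over $j=1,2$ of
\begin{align*}
&\int_{\Delta_k^j}\int\big(G_{r+s_k-s}-S_r\kappa^j\big)(x-z)\,\bar\sigma(z)\,\widetilde W(ds,dz)\\
&\quad+\int_{\Delta_k^j}\int G_{r+s_k-s}(x-z)\,(\Sigma_s-\bar\sigma)(z)\,\widetilde W(ds,dz)
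+\int S_r\kappa^j(x-z)\,(\bar\sigma-\Sigma_k^j)(z)\,\widetilde W(\Delta_k^j\times dz).
\end{align*}
The kernels $G_{s_k-s}$ and $\kappa^j$ are centered with variance $O(\delta)$, so their Fourier transforms differ by $O(\delta\xi^2)$. By Plancherel's identity, the first integral has second moment $\lesssim\delta^3r^{-5/2}$. Estimating the two kernels separately gives the alternative bound $C\delta^{1/2}$.

For the other two integrals we use $\|G_r\|_\infty\lesssim r^{-1/2}$ and $\|S_r\kappa^j\|_\infty\lesssim(r+\delta)^{-1/2}$. Moreover, for large $n$ both kernels integrate $\exp(2\cdot2^{7(n+1)/4}|z|)$ to a bounded quantity. By It\^o's isometry, the squared norms of these integrals are
\[
\lesssim\delta(r+\delta)^{-1/2}\Big(\sup_{s\in\Delta_k^j}|\Sigma_s-\bar\sigma|_{n+1}^2+|\bar\sigma-\Sigma_k^j|_{n+1}^2\Big).
\]
Lemma \ref{reg} gives $|\bar\sigma-\Sigma_k^j|_{n+1}\lesssim\delta^{1/4}$. For $s\in[s_{k-1},s_k]$, the equation for $u$ gives
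\[
u_s-U_{k-1}=S_{s-s_{k-1}}e_{k-1}+\int_{s_{k-1}}^sS_{s-r}c_r\,dr+O_{L^2}(\delta^{1/4}),
\]
uniformly in $x$. Since $|c_r|_{n+1}\lesssim M/h$ and $\Sigma_s=\sigma(u_s)$ on $J$, we get $|\Sigma_s-\bar\sigma|_{n+1}\lesssim M$. This proves the second bound in \eqref{sewh}.

\emph{Step 3: the recursion.}
Since $h\lesssim h^{1/4}\delta^{1/4}$, Lemma \ref{sew} gives, for $k$ in block $n$ and $r\in[0,h]$,
\begin{equation}\label{rec}
\big|S_r(e_k-\bar e_k)\big|_{n+1}\lesssim\delta(r+\delta)^{-3/4}+h^{1/4}M,
\qquad\bar e_k:=S_{s_k-t_n}E_n+\int_{t_n}^{s_k}S_{s_k-s}c_s\,ds .
\end{equation}
We have $|\bar e_k|_{n+1}\lesssim|E_n|_n$. Taking $r=0$ and absorbing the last term for large $n_0$, we obtain $M\lesssim\delta^{1/4}+|E_n|_n$.
At the end of the block, the choice of $c$ gives
\[
\bar e_{2^{n+1}}=\frac2h\int_{t_n+h/2}^{t_{n+1}}S_{t_{n+1}-s}\big(\one_{I_n^c}S_{s-t_n}E_n\big)ds .
\]
On $I_n^c$ we have $w_{n+1}\le\exp(-2^{3n/4})w_n$. Hence $|\bar e_{2^{n+1}}|_{n+1}\lesssim h^{1/4}|E_n|_n$, and \eqref{rec} becomes
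\[
|S_rE_{n+1}|_{n+1}\lesssim\delta_n(r+\delta_n)^{-3/4}+h_n^{1/4}\big(\delta_n^{1/4}+|E_n|_n\big),\qquad r\in[0,h_n].
\]
The field $E_{n_0}$ vanishes on $[0,L]$, so $|E_{n_0}|_{n_0}\lesssim\exp(-c2^{7n_0/4})$.
Induction with $r=0$ gives $|E_n|_n\lesssim\delta_n^{1/4}$ for all $n\ge n_0$. Inserting this bound, we find
\[
\sup_{h_n/2\le r\le h_n}|S_rE_n|_n\lesssim\delta_nh_n^{-3/4}+(h_n\delta_n)^{1/4}.
\]

\emph{Step 4: the cost.}
Since $w_n=1$ on $I_n$,
\[
\E_{\Q_{n+1}}\int_{t_n}^{t_{n+1}}\!\!\int|c_s(y)|^2\,dy\,ds\lesssim\delta_n^2h_n^{-5/2}+(\delta_n/h_n)^{1/2}\lesssim2^{-n/4}.
\]
Therefore $\Ent(\Q_n|\PP)\lesssim2^{-n_0/4}$ for all $n$.
As $|E_n|_n\to0$, the finite-dimensional distributions of $u_{t_n}|_I$ under $\Q_n$ converge to those of $U_\infty|_I$. Under $\PP$ they converge to those of $u_t|_I$. Lower semicontinuity completes the proof.
\end{proof}

\section{Spatial law of nonlinear stochastic heat equations}
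\label{Sec4}
We return to equation \eqref{she}.

\begin{definition}
A mild solution of \eqref{she} is an adapted field $u$, continuous on $(0,\infty)\times\R$, such that
\[
u_t(x)=S_tu_0(x)+\int_0^tS_{t-s}b(u_s)(x)\,ds+\int_0^t\!\!\int G_{t-s}(x-y)\sigma(u_s(y))\,W(ds,dy)
\]
almost surely for every $(t,x)$. The filtration may be larger than that of $W$.
\end{definition}

\begin{assumption}\label{as}
The functions $u_0:\R\to\R^d$ and $b:\R^d\to\R^d$ are bounded and Borel, and $\sigma\in C_b^3(\R^d,\R^{d\times d})$ has a bounded inverse.
\end{assumption}

\subsection{Equivalence to a diffusion}
\begin{theorem}\label{equiv}
Let Assumption \ref{as} hold, and suppose that $(\sigma\sigma^\top)^{-1}$ is a Hessian, as is always the case for $d=1$.
Then for every mild solution $u$, every $t>0$ and every compact interval $I$, the law of $u_t|_I$ is equivalent to $\nu_I$.
In particular, in its own filtration the profile is a semimartingale of the form
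\[
du_t(x)=\sigma(u_t(x))\big(\vartheta(x)\,dx+dB(x)\big),\qquad\int_I|\vartheta(x)|^2dx<\infty\quad\text{a.s.}
\]
The same conclusions hold for every field admissible on an interval $J\supset I$.
\end{theorem}
\begin{proof}
A mild solution is admissible on every $J$. After a translation we may assume that $J\subset[1,L-1]$.
Theorems \ref{chain} and \ref{couple} provide probability measures $\mu_n$, each equivalent to $\nu_I$, such that $\Ent(\mu_n|\Law(u_t|_I))\to0$.
Finiteness of these entropies gives $\nu_I\ll\Law(u_t|_I)$.
If $\nu_I(A)=0$, then $\mu_n(A)=0$ for all $n$, and Pinsker's inequality gives $\PP(u_t|_I\in A)=0$.
The decomposition follows from Girsanov's theorem.
\end{proof}

\subsection{Necessity of the Hessian condition}
The tensor $\cT$ can be read off from a single profile.
Fix indices $\alpha_1,\alpha_2,\alpha_3$ and a compact interval $I'$ in the interior of $I$. For a path $X$ on $I$ and small $\ell$, define
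\[
Y_\ell(X):=\ell^{-2}\int_{I'}\prod_{i=1}^3\big(X^{\alpha_i}(x+i\ell)-X^{\alpha_i}(x+(i-1)\ell)\big)\,dx,
\qquad\bar Y_n:=\frac1n\sum_{j=n+1}^{2n}Y_{2^{-j}} .
\]

\begin{proposition}\label{cubic}
Let Assumption \ref{as} hold. Then $\bar Y_n\to0$ in $L^2(\nu_I)$.
There is a universal constant $c_*>0$ such that, for every mild solution and every $t>0$,
\[
\bar Y_n(u_t)\longrightarrow c_*\int_{I'}\cT^{\alpha_1\alpha_2\alpha_3}(u_t(x))\,dx\qquad\text{in }L^1(\Omega).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the diffusion.}
Under $\nu_I$ we have $Y_\ell=\int K_\ell(y)\,dX^{\alpha_3}(y)$. Here $K_\ell(y)$ is $\ell^{-2}$ times the integral, over $x\in I'\cap[y-3\ell,y-2\ell]$, of the product of the first two increments. It is adapted and bounded in every $L^p$.
Let $\ell'\le\ell$. The variable $K_{\ell'}(y)$ is centered given the path up to $y-3\ell'$. The variable $K_\ell(y)a^{\alpha_3\alpha_3}(X(y))$ is within $C(\ell'/\ell)^{1/2}$, in $L^2$, of a function of that part of the path.
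Hence $|\E Y_\ell Y_{\ell'}|\lesssim(\ell'/\ell)^{1/2}$, and $\E\bar Y_n^2\lesssim1/n$.

\emph{Step 2: notation for the SPDE.}
Put $\lambda:=\ell^{3/5}$ and $s_*:=t-\lambda^2$. For $s\in[s_*,t]$ we write $h:=t-s$, and we set $\omega(h):=1\wedge\ell h^{-1/2}$. For $x\in I'$ define
\begin{gather*}
f_i(h,\cdot):=S_h\one_{[x+(i-1)\ell,\,x+i\ell]},\qquad\psi_i:=-\partial_yf_i,\\
M_i(s):=\int\psi_i(h,y)u_s^{\alpha_i}(y)\,dy,\qquad z:=S_{\lambda^2}u_{s_*}(x).
\end{gather*}
The process $M_i$ is a continuous semimartingale, and $M_i(t)$ is the $i$-th increment in $Y_\ell(u_t)$. Writing $\sigma^\alpha$ for the $\alpha$-th row of $\sigma$,
\[
dM_i=\int\psi_i\,b^{\alpha_i}(u_s)\,dy\,ds+\int\psi_i\,\sigma^{\alpha_i}(u_s)\,W(ds,dy).
\]
Gaussian bounds and \eqref{holder} give
\begin{gather*}
|\psi_i(h,y)|\lesssim\omega(h)\sum_{j=0}^3G_{2h}(y-x-j\ell),\\
\|M_i(s)\|_p\lesssim(\ell\omega(h))^{1/2}\le\lambda^{1/2}\omega(h),\qquad
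\|u_s(y)-z\|_p\lesssim\lambda^{1/2}+|y-x|^{1/2}.
\end{gather*}
In particular $\int|\psi_i\psi_j|\,dy\lesssim\omega^2h^{-1/2}$. In integrals against $|\psi_i|$, powers of $|y-x|$ may be replaced by powers of $\ell+h^{1/2}\lesssim\lambda$. We also have
\[
\int_0^\infty\omega^2h^{-1/2}dh\lesssim\ell,\qquad\int_0^{\lambda^2}\omega^2dh\lesssim\ell^2|\log\ell| .
\]
A term is called negligible if its integral over $x\in I'$ is $o(\ell^2)$ in $L^1(\Omega)$.
Below, sums run over $k\in\{1,2,3\}$, and $i,j$ denote the other two indices.

Apply It\^o's formula to $M_1M_2M_3$ on $[s_*,t]$. The initial value is $O(\ell^3\lambda^{-3/2})$, and the terms containing $b$ are $O(\ell^3|\log\ell|)$. Both are negligible. There remain a martingale and
\begin{equation}\label{bracket}
\sum_k\int_{s_*}^tM_k(s)\int\psi_i\psi_j(h,y)\,a^{\alpha_i\alpha_j}(u_s(y))\,dy\,ds .
\end{equation}
We expand $a(u_s(y))$ to first order around $z$. The remainder contributes $O(\ell^{3/2}\lambda)$, which is negligible.

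\emph{Step 3: the term of order zero.}
Let $\Phi_k(h):=\int f_if_j\,dy$. Then $\Phi_k(0)=0$, $\Phi_k'=-\int\psi_i\psi_j\,dy$ and $0\le\Phi_k\lesssim\ell\omega$.
After integration by parts, the term of order zero in \eqref{bracket} equals
\[
-\sum_ka^{\alpha_i\alpha_j}(z)\Big(M_k(s_*)\Phi_k(\lambda^2)+\int_{s_*}^t\Phi_k(h)\,dM_k(s)\Big).
\]
The boundary term is $O(\ell^3\lambda^{-3/2})$ and the part containing $b$ is $O(\ell^3|\log\ell|)$. So only the martingale part is not negligible. Together with the martingale from Step 2, it contributes to $Y_\ell(u_t)$ the variable
\[
\mathcal N_\ell:=\ell^{-2}\sum_k\int_{s_*}^t\!\int\Big[\int_{I'}\big(M_iM_j-a^{\alpha_i\alpha_j}(z)\Phi_k\big)\psi_k\,dx\Big]\sigma^{\alpha_k}(u_s(y))\,W(ds,dy).
\]
By the inequalities of Minkowski and Young, the expression in square brackets has norm $\lesssim\ell\omega(h)^2$ in $L^2(\Omega\times\R)$. Thus, for $\ell'\le\ell$,
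\[
|\E\,\mathcal N_\ell\,\mathcal N_{\ell'}|\lesssim\frac1{\ell\ell'}\int_0^\infty\Big(1\wedge\frac{\ell^2}h\Big)\Big(1\wedge\frac{\ell'^2}h\Big)dh\lesssim\Big(\frac{\ell'}{\ell}\Big)^{1/2}.
\]
The averages of $\mathcal N_{2^{-j}}$ over $n<j\le2n$ therefore tend to zero in $L^2$.

\emph{Step 4: the term of order one.}
This term is
\[
\sum_k\sum_{l=1}^d\partial_la^{\alpha_i\alpha_j}(z)\int_{s_*}^t\!\int\psi_i\psi_j(h,y)\,M_k(s)\big(u_s^l(y)-z^l\big)\,dy\,ds .
\]
For fixed $(s,y)$, put $\widetilde M(r):=S_{s-r}u_r^l(y)-z^l$ for $r\in[s_*,s]$. Then $\|\widetilde M(r)\|_p\lesssim\lambda^{1/2}+|y-x|^{1/2}$. We apply It\^o's formula to $M_k\widetilde M$ on $[s_*,s]$ and treat the four resulting terms.

For the initial value, $\|M_k(s_*)\|_2\lesssim\ell\lambda^{-1/2}$ and $\|\widetilde M(s_*)\|_2\lesssim h^{1/4}+|y-x|^{1/2}$. Its contribution is $O(\ell^{5/2}\lambda^{-1/2})$. The terms containing $b$ contribute $O(\ell\lambda^{5/2})$. Both are negligible.

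For the stochastic integral against $W(dr,dy')$, fix $s$ and integrate first in $y$ and in $x\in I'$. By Young's inequality, the resulting integrand has norm $\lesssim\omega(h)^2h^{-1/2}\lambda^{1/2}\omega(t-r)$ in $L^2(\Omega\times\R)$. It\^o's isometry and integration in $s$ give the bound $C\ell^2(\lambda|\log\ell|)^{1/2}$. This is negligible too.

The covariation is
\[
\int_{s_*}^s\!\int\psi_k(t-r,y')\,G_{s-r}(y-y')\,a^{\alpha_kl}(u_r(y'))\,dy'\,dr .
\]
Replacing $u_r(y')$ by $z$ changes it by $O(\lambda^{1/2}\ell|\log\ell|)$, whose contribution is negligible.
Let $\Psi_k(h,y):=\int_{-\infty}^yf_k(h,y')\,dy'-\ell/2$, so that $\partial_h\Psi_k=-\psi_k/2$. After the replacement, the covariation equals
\[
a^{\alpha_kl}(z)\int_h^{\lambda^2}\psi_k(2h'-h,y)\,dh'=a^{\alpha_kl}(z)\big(\Psi_k(h,y)-\Psi_k(2\lambda^2-h,y)\big).
\]
We have $|\Psi_k|\le\ell/2$ and $|\Psi_k(2\lambda^2-h,y)|\lesssim\ell(|y-x|+\ell)/\lambda$. Hence we may drop the last term and extend the integral in $h$ to $(0,\infty)$, at a negligible cost $O(\ell^3|\log\ell|/\lambda)$.
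Since $\|z-u_t(x)\|_2\to0$, scaling now gives
\begin{equation}\label{Yl}
Y_\ell(u_t)=\mathcal N_\ell+\sum_kc_k\int_{I'}\sum_l\big(a^{\alpha_kl}\partial_la^{\alpha_i\alpha_j}\big)(u_t(x))\,dx+o_{L^1}(1).
\end{equation}
Here $c_k:=\int_0^\infty\int\psi_i\psi_j\Psi_k\,dy\,dh$, computed with $\ell=1$ and $x=0$.

\emph{Step 5: the constants.}
The heat equation gives
\[
\frac d{dh}\int f_if_j\Psi_k\,dy=-\int\psi_i\psi_j\Psi_k\,dy+\int f_if_j\,\partial_yf_k\,dy .
\]
The integral $\int f_if_j\Psi_k\,dy$ is bounded by $\Phi_k(h)$, so it vanishes at $h=0$ and $h=\infty$.
With $\bar x:=(x_1+x_2+x_3)/3$, we obtain
\[
c_k=\int_0^\infty\!\!\int f_if_j\,\partial_yf_k\,dy\,dh
=\int_0^\infty\!\!\int_{[0,1]\times[1,2]\times[2,3]}\frac{x_k-\bar x}h\int\prod_{i'=1}^3G_h(y-x_{i'})\,dy\,dx_1dx_2dx_3\,dh .
\]
Thus $c_3>0$, and reflection gives $c_1=-c_3$ and $c_2=0$. The proposition follows from \eqref{Yl} and Step 3, with $c_*=c_3$.
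\end{proof}

\begin{theorem}\label{sing}
Let Assumption \ref{as} hold, let $u$ be a mild solution, let $t>0$ and let $I$ be a compact interval.
If $(\sigma\sigma^\top)^{-1}$ is not a Hessian, then $\Law(u_t|_I)$ is not absolutely continuous with respect to $\nu_I$.
If $\cT\ne0$ Lebesgue-almost everywhere, the two measures are mutually singular.
\end{theorem}
\begin{proof}
Choose a subsequence along which both limits in Proposition \ref{cubic} hold almost surely, for all indices and all $I'$ with rational endpoints.
Let $\Gamma$ be the Borel set of paths on which all these statistics tend to zero along the subsequence. Let $\Gamma_0$ be the set of paths $X$ with $\cT(X(x))=0$ for all $x\in I$. Then
\[
\nu_I(\Gamma)=1,\qquad\{u_t|_I\in\Gamma\}=\{u_t|_I\in\Gamma_0\}\quad\text{a.s.}
\]
If $\cT\ne0$ almost everywhere, then $\nu_I(\Gamma_0)=0$, and $\Gamma\setminus\Gamma_0$ separates the two measures.

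For the first claim, Lemma \ref{hess} gives a ball, with center $v$, on which $\cT\ne0$. Fix $x\in I$. It suffices to show that $u_t(x)$ lies in this ball with positive probability.
As in Step 1 of the proof of Theorem \ref{couple}, there is an equivalent measure under which $u$ has, on $[t-h,t]$, the additional drift $h^{-1}(v-S_hu_{t-h}(x))\one_{[x-1,x+1]}$. Under that measure $\|u_t(x)-v\|_2\lesssim h^{1/4}$. It remains to take $h$ small.
\end{proof}

\subsection{Unbounded and degenerate coefficients}
Let $d=1$, let $b_0,\sigma_0:\R\to\R$ be locally bounded Borel functions, and let $J_0$ be an open interval.
A \emph{local solution} is a continuous adapted field $u$ on $(0,t]\times J_0$ such that, for every $\chi\in C_c^\infty(J_0)$,
\[
d\int u_s\chi\,dx=\int\big(\tfrac12u_s\chi''+b_0(u_s)\chi\big)dx\,ds+\int\sigma_0(u_s)\chi\,W(ds,dx).
\]
No initial or boundary condition is imposed. Let $\mathbb W_I$ be the law of Brownian motion on $I$ with a standard Gaussian starting point.

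\begin{theorem}\label{local}
Suppose that $\sigma_0$ is of class $C^3$ and does not vanish on an open interval $O$, and let $F'=1/\sigma_0$ on $O$.
For every local solution, every compact interval $I\subset J_0$ and every Borel set $A$ with $\mathbb W_I(A)=0$,
\[
\PP\big(u_t(I)\subset O,\ F(u_t)|_I\in A\big)=0 .
\]
\end{theorem}
\begin{proof}
Fix $t_0\in(0,t)$, a compact interval $J'\subset J_0$ containing $I$ in its interior, and a compact interval $O'\subset O$.
Let $\tau$ be the first time in $[t_0,t]$ at which $u_s(J')$ is not contained in the interior of $O'$, with $\tau=\infty$ if there is none.
By continuity, countably many events of the form $\{\tau=\infty\}$ cover $\{u_t(I)\subset O\}$. So it suffices to consider one of them.

Choose $\sigma\in C_b^3(\R)$, bounded away from zero, with $\sigma=\sigma_0$ on $O'$. Choose a smooth $\chi$ supported in $J'$ and equal to one on an open interval $J\supset I$.
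Define $\hat u$ on $[t_0,t]$ by the equation of Definition \ref{adm}, with initial value $\chi u_{t_0}\one_{\tau>t_0}$ and, for $s>t_0$,
\[
b_s^0=\big(\chi b_0(u_s)+\tfrac12\chi''u_s\big)\one_{s\le\tau},\qquad b_s^1=-\chi'u_s\one_{s\le\tau},\qquad
\Sigma_s=\chi\sigma_0(u_s)\one_{s\le\tau}+\sigma(\hat u_s)\one_{s>\tau}.
\]
This equation is Lipschitz in $\hat u$ and is solved by Picard iteration.
We have $\frac12\chi u''=\frac12(\chi u)''-(\chi'u)'+\frac12\chi''u$ in the sense of distributions. Hence $\hat u=\chi u$ up to time $\tau$ on $\{\tau>t_0\}$, and $\hat u$ is admissible on $J$, with time origin $t_0$.
By Theorem \ref{equiv}, $\Law(\hat u_t|_I)$ is equivalent to $\nu_I$.

Let $\hat F$ be the primitive of $1/\sigma$ that agrees with $F$ on $O'$. By It\^o's formula, $\hat F$ maps the diffusion \eqref{diff} to a Brownian motion with bounded drift. So $\PP(\hat F(\hat u_t)|_I\in A)=0$. On $\{\tau=\infty\}$ we have $\hat F(\hat u_t)=F(u_t)$ on $I$, which proves the theorem.
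\end{proof}

\begin{remark}
Any rate $N_k=k^p$ with $2<p<5/2$ would serve. The lower bound makes the errors in Proposition \ref{burke} summable, and the upper bound makes the cost of the coupling finite.
We do not claim that three derivatives of $\sigma$ are necessary. They are used in \eqref{RP}, and our proof does not cover merely Lipschitz coefficients.
When $\cT\not\equiv0$, Theorem \ref{sing} rules out absolute continuity, but it does not decide whether the profile is a semimartingale.
\end{remark}

\section{Examples}
\label{Sec5}
We first consider the scalar equations
\[
\partial_tu=\tfrac12\partial_x^2u+\sqrt u\,\dot W,\qquad
\partial_tv=\tfrac12\partial_x^2v+v(1-v)+\sqrt{v(1-v)}\,\dot W .
\]
The first is satisfied by the density of super-Brownian motion \cite{KS88}. The second is the stochastic Fisher--KPP equation, with $0\le v\le1$.
Theorem \ref{local} applies with $O=(0,\infty)$ and $O=(0,1)$, respectively. No pathwise uniqueness is needed.

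\begin{theorem}
Let $t>0$ and let $I$ be a compact interval. The law of $2\sqrt{u_t}$ on $I$, restricted to the event $\{u_t>0\text{ on }I\}$, is absolutely continuous with respect to $\mathbb W_I$. The same holds for $2\arcsin\sqrt{v_t}$ on the event $\{0<v_t<1\text{ on }I\}$.
\end{theorem}

All almost sure properties of Brownian paths \cite{MP10} transfer in this way. For instance, on these events the profile has no point of increase in the interior of $I$, and it attains its maximum over $I$ at exactly one point. For scalar equations satisfying Assumption \ref{as}, these statements hold with probability one.

Finally, let $d\ge2$ and let Assumption \ref{as} hold.
If $\sigma(v)=\operatorname{diag}(\sigma_1(v_1),\dots,\sigma_d(v_d))$, then $g$ is the Hessian of a sum of functions of one variable. So Theorem \ref{equiv} applies, however the drift couples the components.
If instead $\sigma(v)=\theta(v)\,\mathrm{Id}$ with $\theta$ scalar, then $\partial_lg_{ii}-\partial_ig_{li}=\partial_l\theta^{-2}$ for $i\ne l$. Thus $\cT$ vanishes only at the critical points of $\theta$.
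For example, with $\theta(v)=2+\sin v_1$, the law of the profile is singular with respect to the law of \eqref{diff} on every compact interval.

\end{document}
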